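\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\def\BC{{\mathbb{C}}}
\def\BG{{\mathbb{G}}}
\def\BP{{\mathbb{P}}}
\def\BR{{\mathbb{R}}}
\def\BX{{\mathbb{X}}}
\def\BZ{{\mathbb{Z}}}
\def\cC{{\mathcal{C}}}
\def\cD{{\mathcal{D}}}
\def\cE{{\mathcal{E}}}
\def\cH{{\mathcal{H}}}
\def\cO{{\mathcal{O}}}
\def\cP{{\mathcal{P}}}
\def\cW{{\mathcal{W}}}
\def\sH{{\mathsf{H}}}
\def\Br{\mathrm{Br}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coh}{coh}
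\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Chains of roots and Kleinian singularities]
      {Chains of affine roots and stability conditions on Kleinian singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the derived category of the minimal resolution of a Kleinian singularity of type $D$ or $E$, with support
on the exceptional fibre. We prove that the affine braid group acts faithfully on this category and transitively on
its spherical objects, describe the autoequivalences, and show that the space of stability conditions is connected
and contractible. Together with the $A$-type results of Ishii, Ueda, and Uehara, this settles Bridgeland's conjecture
for all Kleinian singularities. The proof sorts objects by the monotonicity of their chains of roots, which resembles an
idea of Elkins and Tsymbaliuk.
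\end{abstract}

\maketitle


\section{Introduction}

\subsection{Summary}
\

Let $G\subset SL_2(\BC)$ be a nontrivial finite subgroup, $X\to\BC^2/G$ the minimal resolution, and
$\cD\subset D^b(\coh X)$ the subcategory of complexes supported on the exceptional fibre. The McKay
correspondence~\cite{KV} equips $\cD$ with a heart $\cH$ of finite length. Its simple objects $\{S_i\}_{i\in I}$ are
spherical and are labeled by the vertices of an affine Dynkin diagram $\Gamma$. The twists in these objects~\cite{ST}
define an action of the affine braid group $\Br$ of $\Gamma$ on $\cD$.

In~\cite{B4}, Bridgeland identified one component of the space $\Stab(\cD)$ of stability conditions with a covering
of the space of regular orbits of the affine Weyl group. The local version of his conjecture on K3
surfaces~\cite{B3}, along with the problems of Ishii and Uehara~\cite{IU}, amounts to the following assertions:
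\begin{enumerate}[leftmargin=1cm]
\item[(A)] the action of $\Br$ on $\cD$ is faithful;
\item[(B)] every spherical object of $\cD$ has the form $gS_i$ with $g\in\Br$;
\item[(C)] up to $\Br$, shifts, and line bundles, every autoequivalence of $\cD$ permutes the skyscraper sheaves;
\item[(D)] $\Stab(\cD)$ is connected and simply connected.
\end{enumerate}

In type $A$, assertions (B), (C) were proved in~\cite{IU} and (A), (D) in~\cite{IUU}. These works depend on an explicit
list of the pure sheaves on a chain of rational curves. In types $D$ and $E$, there are analogous theorems for the
smaller category attached to the \emph{finite} Dynkin diagram: see~\cite{BT,LQ} for faithfulness, and~\cite{BDL,HW}
for spherical objects and connectedness. Their proofs use the finiteness of the root system. For $\cD$ itself, the
tilts of $\cH$ were classified in~\cite{Sh}. To the best of our knowledge, (A)--(D) have remained open in types
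$D$ and $E$.

Here we prove all four assertions in these types: (A) is Theorem~\ref{thm:faithful}, (B) is
Theorem~\ref{thm:spherical}, (C) is Corollary~\ref{cor:auteq}, and (D) is contained in Theorem~\ref{thm:stab}, which
states that
\begin{equation*}
  \Stab(\cD)\ \text{is contractible}.
\end{equation*}

The organizing idea has a parallel in the study of affine Lyndon words by Elkins and Tsymbaliuk~\cite{ET}. For their convex
order on affine roots, each chain $\alpha,\alpha+\delta,\alpha+2\delta,\ldots$ is monotone. The increasing and
decreasing chains polarize the finite root system, and each class of chains is then treated by its own induction. We
use a similar polarization for the order by slopes on an orbifold line $\BX$ whose
cotangent bundle is derived equivalent to $X$. In this setting the sign of a chain is the classical defect
of~\cite{DR}, and there is also a third class of chains, the flat ones.

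The two kinds of chains behave differently. A thick subcategory of $D^b(\coh\BX)$ that meets an increasing or a
decreasing chain is generated by an exceptional sequence (Lemma~\ref{lem:admissible}), just as in finite type. This
fails for flat chains. They form three components of type $A$, the same ones that cause the failure of the lattice
property in~\cite{MS}. Our main new step, Proposition~\ref{prop:local}, shows that these components can be handled one
at a time, provided that widths are measured against the monotone part.

Several other tools have known origins. Simplifying an object by twists in its extreme factors is the method
of~\cite{BDL,HW}. The grading we use, and its link with the dual presentation of the braid group, appear in~\cite{LQ}
for finite Dynkin diagrams. The relation between twists and mutations is as in~\cite{B1}, and equivariant structures on
rigid objects were exploited in~\cite{Po,Se}. Assertions (A) and (D) rely on the dual presentation of affine braid
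groups~\cite{MS}, and contractibility also uses the $K(\pi,1)$ theorem of~\cite{PS}.

\subsection{Outline}
\

\noindent
The paper is arranged as follows:
\begin{itemize}[leftmargin=0.5cm]
\item Section~\ref{sec:setup} realizes $\cD$ on the cotangent bundle of $\BX$ and introduces its graded version.
\item Section~\ref{sec:earlier} states the results on exceptional sequences, braid groups, and stability conditions
that we quote.
\item Section~\ref{sec:chains} defines the polarization by chains and proves the local orthogonality.
\item Section~\ref{sec:transitivity} classifies spherical objects and spherical collections of shape $\Gamma$.
\item Section~\ref{sec:faithful} proves faithfulness and treats autoequivalences and $\Stab(\cD)$.
\end{itemize}


\section{Setup and Basic Properties}\label{sec:setup}

From now on, $G$ is of type $D$ or $E$. Thus $-1\in G$ and $\Gamma$ is a tree. We set $n=|I|$ and write
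$\Hom^*(A,B)=\bigoplus_m\Hom(A,B[m])$. An object $M\in\cD$ is \textbf{spherical} if
$\Hom^*_\cD(M,M)=\BC\oplus\BC[-2]$.

\subsection{The orbifold line}
\

Let $\{\rho_i\}_{i\in I}$ be the irreducible representations of $G$, with $\rho_0$ trivial, and let $d_i=\dim\rho_i$.
Then $\BC^2\otimes\rho_i=\bigoplus_{j\sim i}\rho_j$, where $\sim$ denotes adjacency in $\Gamma$. We call $i$ even or odd
according as $-1$ acts on $\rho_i$ by $1$ or by $-1$. Adjacent vertices have opposite parities.

Let $\BX$ be the quotient stack of $\BP^1$ by $G/\{\pm1\}$, and let $p\colon\BX\to\Sigma$ be its coarse curve. Put
$\cE=D^b(\coh\BX)$ and $\tau=-\otimes\cO(-2)$, so that $\tau[1]$ is the Serre functor. Every object of $\cE$ is a direct
sum of shifts of indecomposable sheaves, and these are of two kinds (see~\cite{GL,Ki}):
\begin{itemize}[leftmargin=0.7cm]
\item the bundles $F_{i,k}=\rho_i\otimes\cO(k)$, where $k$ has the parity of $i$;
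\item torsion sheaves lying over a closed point $x\in\Sigma$.
\end{itemize}
The latter are uniserial and are determined by their socle and length. Their composition factors run cyclically through
the $n_x$ simple sheaves over $x$, where $n_x$ is the order of the stabilizer. We call such a sheaf \textbf{long} if its
length is at least $n_x$. An indecomposable sheaf $E$ is \textbf{exceptional}, that is $\Hom^*(E,E)=\BC$, unless it is a
long torsion sheaf.

The bundles satisfy
\begin{equation}\label{eq:bundles}
\begin{gathered}
  \Hom^*(F_{i,k},F_{j,k})=\BC^{\delta_{ij}},\qquad \Hom^*(F_{i,k},F_{j,k-1})=0,\\
  \Hom^*(F_{j,k-1},F_{i,k})=\BC\ \text{ (in degree $0$) if } i\sim j,\ \text{ and } 0 \text{ otherwise},
\end{gathered}
\end{equation}
and fit into the Euler sequences
\begin{equation}\label{eq:euler}
  0\to F_{i,k-2}\to\bigoplus_{j\sim i}F_{j,k-1}\to F_{i,k}\to0.
\end{equation}
Let $S_i^{(k)}=F_{i,k}$ if $i$ and $k$ have the same parity, and $S_i^{(k)}=F_{i,k-1}[1]$ otherwise. The sum $P$ of all
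$F_{i,0}$ and $F_{j,1}$ is a tilting bundle. It identifies $\cE$ with the derived category of a bipartite quiver on
$\Gamma$, and the objects $S_i^{(0)}$ with the simple representations.

\subsection{The graded category}
\

Let $\pi\colon Y\to\BX$ be the cotangent bundle. Then $\pi^*P$ is a tilting bundle, and its endomorphism algebra is that
of the $G$-equivariant sheaf $\bigoplus_i\rho_i\otimes\cO_{\BC^2}$. Combined with~\cite{KV}, this identifies $\cD$ with
the subcategory of $D^b(\coh Y)$ supported on the zero section, and $S_i$ with $S_i^{(0)}$. We use this identification
throughout.

The group $\BG_m$ dilates the fibres of $\pi$. Let $\cC$ be the $\BG_m$-equivariant version of $\cD$. Its objects are
complexes of graded modules over $\pi_*\cO_Y=\bigoplus_{k\geq0}\cO(2k)$. For $M\in\cC$, let $M_k\in\cE$ be the
\textbf{component} of degree $k$, and let $\sh{1}$ be the functor that raises all degrees by one. The functors
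$M\mapsto M_k$ are exact, and $M$ is a finite iterated extension of the objects $M_k\sh{k}$. We write $\cC_{[a,b]}$ and
$\cC_{\geq0}$ for the subcategories of objects whose components vanish outside the indicated range. We have
\begin{equation}\label{eq:serre}
\begin{gathered}
  \Hom^m_\cD(M,N)=\bigoplus_j\Hom^m(M,N\sh{j}),\\
  \Hom^m(M,N)\cong\Hom^{2-m}(N,M\sh{1})^\vee,
\end{gathered}
\end{equation}
where $\Hom$ without a subscript is taken in $\cC$.

Let $\sH(M,N)\in D^b(\coh\Sigma)$ be the degree zero part of $p_*\pi_*R\mathcal{H}om_Y(M,N)$. Its hypercohomology is
$\Hom^*(M,N)$. For $A,B\in\cE$, the Koszul resolution of the zero section gives
\begin{equation}\label{eq:koszul}
  \sH(A,B\sh{j})=
  \begin{cases}
    p_*R\mathcal{H}om_\BX(A,B) & \text{if } j=0,\\
    p_*R\mathcal{H}om_\BX(A,\tau B)[-1] & \text{if } j=1,\\
    0 & \text{otherwise}.
  \end{cases}
\end{equation}
In particular, $\cE=\cC_{[0,0]}$ is a full subcategory of $\cC$.

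The categories $\cE$ and $\cD$ have the same Grothendieck group $K$, with basis $[S_i]$. The Euler form $(\cdot,\cdot)$
of $\cD$ is the symmetrization of the Euler form $\chi$ of $\cE$, and it makes $K$ the root lattice of $\Gamma$. Its
radical is generated by $\delta=\sum_i d_i[S_i]$, the class of a general point of $\BX$. Also $K(\cC)=K[t^{\pm1}]$,
with $t$ acting as $\sh{1}$.

\begin{definition}
An object $M\in\cC$ is \textbf{nonnegative} if $\Hom^*(M,M\sh{-j})=0$ for all $j>0$.
\end{definition}

The next lemma follows by a standard argument, cf.~\cite{Po,Se}.

\begin{lemma}\label{lem:lift}
Every spherical object of $\cD$ lifts to $\cC$. The lift is nonnegative, and it is unique up to the functors $\sh{k}$.
\end{lemma}

\begin{proof}
Let $M$ be spherical, and let $a,b\colon\BG_m\times Y\to Y$ be the action and the projection. Since $M$ has proper
support, $N=R\Hom(b^*M,a^*M)$ is a perfect complex over $\BC[z^{\pm1}]$, with derived fibres $R\Hom(M,z^*M)$. As
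$\Hom^1_\cD(M,M)=0$, the module $H^1(N)$ vanishes near $z=1$. Hence $\mathrm{id}_M$ extends to a morphism
$b^*M\to a^*M$, which is invertible over a neighborhood of $1$. The set of all $z$ with $z^*M\cong M$ is a subgroup, so
it equals $\BG_m$.

The cohomology of the fibres of $N$ thus has constant dimension. Therefore $H^0(N)$ is free of rank one, and a generator
is an isomorphism $\theta\colon b^*M\to a^*M$. We normalize it by $\theta_1=\mathrm{id}$. The cocycle condition then
holds up to a unit $u\in\BC[y^{\pm1},z^{\pm1}]$ with $u(1,z)=u(y,1)=1$, which forces $u=1$. Since $M$ has no negative
self-extensions, it descends to $[Y/\BG_m]$ by the gluing lemma for complexes (\cite[3.2.4]{BBD}, see also~\cite{Li}).

By~\eqref{eq:serre}, the two summands of $\Hom^*_\cD(M,M)$ have degrees $j=0$ and $j=1$, so the lift is nonnegative.
For two lifts $M',M''$, the space $\Hom_\cD(M',M'')$ is spanned by an isomorphism, which must then be homogeneous.
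\end{proof}

\subsection{Twists}
\

Exceptional objects $(E_1,\ldots,E_s)$ of $\cE$ form an \textbf{exceptional sequence} if $\Hom^*(E_b,E_a)=0$ for $a<b$.
We call a thick subcategory of $\cE$ \textbf{admissible} if it is generated by such a sequence. Orthogonals are always
taken inside $\cE$:
\begin{equation*}
  \cW^\perp=\{A\in\cE\mid\Hom^*(\cW,A)=0\},\qquad {}^\perp\cW=\{A\in\cE\mid\Hom^*(A,\cW)=0\}.
\end{equation*}

An exceptional object $E\in\cE$ is spherical in $\cD$. Its twist~\cite{ST} has an equivariant kernel, and so lifts to the
autoequivalence of $\cC$ given by
\begin{equation*}
  T_E(M)=\Cone\Big(\bigoplus_j\Hom^*(E\sh{j},M)\otimes E\sh{j}\to M\Big).
\end{equation*}
This formula shows that $T_{\Phi E}(\Phi M)\cong\Phi T_E(M)$ for any autoequivalence $\Phi$ commuting with $\sh{1}$. As
in~\cite{ST}, the $T_{S_i}$ satisfy the braid relations. Hence $\Br$ acts on isomorphism classes of objects of $\cC$,
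compatibly with its action on $\cD$, with the generator $\sigma_i$ acting by $T_{S_i}$. From~\eqref{eq:serre}
and~\eqref{eq:koszul}, we get
\begin{equation}\label{eq:twist}
  T_E(E)=E\sh{-1}[-1],\qquad T_E(A)=L_E(A)\ \text{ for } A\in{}^\perp E,
\end{equation}
where $L_E(A)=\Cone(\Hom^*(E,A)\otimes E\to A)$ is the left mutation. In particular, $T_E$ acts on $K[t^{\pm1}]$ with
determinant $-t^{-1}$.

\begin{lemma}\label{lem:twist}
Let an exceptional sequence $(E_1,\ldots,E_s)$ generate $\cW$, and set $T=T_{E_1}\cdots T_{E_s}$. Then:
\begin{enumerate}[leftmargin=0.8cm]
\item $T(\cW)=\cW\sh{-1}$ and $T({}^\perp\cW)=\cW^\perp$;
\item $T(\cE)\subset\cC_{[-1,0]}$ and $T^{-1}(\cE)\subset\cC_{[0,1]}$;
\item for $M\in\cC_{\geq0}$, we have $T(M)\in\cC_{\geq0}$ if and only if $\cW\subset M_0^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:twist}, $T$ acts on ${}^\perp\cW$ as the mutation $L_{E_1}\cdots L_{E_s}$, which maps it onto $\cW^\perp$.
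We prove the other claim of (1) by induction on $s$. Let $\cW'$ be generated by $E_1,\ldots,E_{s-1}$. The category $\cW$
is generated by $E_s$ and $\cW\cap{}^\perp E_s$, which $T_{E_s}$ sends to $E_s\sh{-1}[-1]$ and onto $\cW'$,
respectively. The remaining twists send $\cW'$ onto $\cW'\sh{-1}$, and $E_s$ to $L_{E_1}\cdots L_{E_{s-1}}(E_s)$. The
latter object generates $\cW$ together with $\cW'$, so (1) follows.

Each $A\in\cE$ fits into a triangle $A'\to A\to A''$ with $A'\in{}^\perp\cW$ and $A''\in\cW$. By (1), we have
$T(A)\in\cC_{[-1,0]}$, and $T(A)_{-1}=0$ if and only if $A''=0$. Using the pair $\cW,\cW^\perp$ instead, we get the claim
about $T^{-1}$. Finally, (3) holds because $T(M)_{-1}=T(M_0)_{-1}$.
\end{proof}


\section{Earlier Results}\label{sec:earlier}

This section collects the theorems that we quote, together with one consequence.

\subsection{Exceptional sequences and dual braids}
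\

Since $\cE$ is the derived category of an acyclic quiver, the results of~\cite{CB} apply.

\begin{theorem}[\cite{CB}]\label{thm:CB}
Both orthogonals of an admissible subcategory are admissible. An exceptional sequence generates $\cE$ if and only if it
has length $n$. Up to shifts of their terms, any two sequences of length $n$ are related by the mutations
$(E,F)\mapsto(L_EF,E)$ of adjacent terms and their inverses.
\end{theorem}

It follows that any exceptional object $E$ of an admissible subcategory $\cW$ is the last term of an exceptional sequence
generating $\cW$. Indeed, $\cW\cap E^\perp$ is the right orthogonal of the admissible subcategory generated by $E$ and
${}^\perp\cW$.

Let $W$ be the affine Weyl group of $\Gamma$, and let $s_E$ be the reflection in $[E]$. The $S_i$ form an exceptional
sequence when the odd vertices are listed first. Let $\bar c\in W$ be the corresponding Coxeter element, which has
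infinite order. Since $s_Es_F=s_{L_EF}s_E$, Theorem~\ref{thm:CB} gives $s_{E_1}\cdots s_{E_n}=\bar c$ for every
exceptional sequence of length $n$.

\begin{theorem}[{\cite[Theorem C]{MS}}, see also~\cite{PS}]\label{thm:MS}
Let $R$ be the set of reflections occurring in factorizations of $\bar c$ into $n$ reflections. Let $\Br^*$ be the group
generated by the set $R$, subject to the relations that all these factorizations have the same product. Then
$\sigma_i\mapsto s_{S_i}$ defines an isomorphism $\Br\to\Br^*$.
\end{theorem}

For an exceptional object $E$, let $\beta_E\in\Br$ be the element corresponding to $s_E\in R$.

\begin{corollary}\label{cor:dual}
(a) The element $\beta_E$ is conjugate to some $\sigma_i$ and acts on objects as $T_E$. Up to a shift, $E$ lies in the
$\Br$-orbit of some $S_i$.

\noindent
(b) If an exceptional sequence $(E_1,\ldots,E_s)$ generates $\cW$, then $\beta_\cW:=\beta_{E_1}\cdots\beta_{E_s}$ depends
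only on $\cW$.

\noindent
(c) Let $c=\beta_\cE$. Every element of $\Br$ equals $vc^{-N}$, where $N\geq0$ and $v$ is a product of elements $\beta_E$.
\end{corollary}

\begin{proof}
For an exceptional pair $(E,F)$, we have $L_EF=T_EF$ and $\beta_{L_EF}=\beta_E\beta_F\beta_E^{-1}$. Thus (a), which is
clear for the $S_i$, is preserved by mutations and their inverses. For (b), append a fixed exceptional sequence
generating ${}^\perp\cW$, apply the relations of $\Br^*$, and cancel.

For (c), let $\cW={}^\perp E$ and let $E'$ be an exceptional object generating ${}^\perp\cW$. Then
$c=\beta_E\beta_\cW=\beta_\cW\beta_{E'}$. This gives $\beta_E^{-1}=\beta_\cW c^{-1}$ and
$c^{-1}\beta_E=\beta_{E'}c^{-1}$, so all inverses can be moved to the right.
\end{proof}

\subsection{Stability conditions}
\

Let $\Stab(\cD)$ be the space of locally finite stability conditions~\cite{B2}. Let $\Stab_0(\cD)$ be the component
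containing those for which all $S_i$ are stable with phases in $(0,1)$. Finally, let
$\mathfrak{h}^{\mathrm{reg}}\subset\Hom(K,\BC)$ consist of the maps that vanish on no root.

\begin{theorem}[\cite{B4}]\label{thm:bridgeland}
The component $\Stab_0(\cD)$ is preserved by $\Br$, and the central charge makes it a regular covering of
$\mathfrak{h}^{\mathrm{reg}}/W$. The fundamental group of the base is $\Br\times\BZ$. It acts on the covering through
the twists $T_{S_i}$ and the shift $[2]$.
\end{theorem}

The space $\mathfrak{h}^{\mathrm{reg}}$ is the product of $\BC^\times$ with the complement of the complexified affine
reflection arrangement. The main theorem of~\cite{PS} therefore reads as follows.

\begin{theorem}[\cite{PS}]\label{thm:PS}
The universal covering of $\mathfrak{h}^{\mathrm{reg}}/W$ is contractible.
\end{theorem}


\section{Chains}\label{sec:chains}

\subsection{The polarization}
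\

The set of roots is $\Delta=\{\alpha\in K\setminus\{0\}\mid(\alpha,\alpha)\leq2\}$. It consists of the nonzero multiples
of $\delta$ and of finitely many \textbf{chains} $\alpha+\BZ\delta$ with $(\alpha,\alpha)=2$. The chains are the roots
of a finite root system in $K/\BZ\delta$. A central charge orders the roots by their arguments, and the following is the
counterpart of the monotonicity in~\cite{ET}.

\begin{lemma}\label{lem:monotone}
Let $Z\colon K\to\BC$ be additive.

\noindent
(a) Suppose that $Z(\delta)\neq0$. As $k$ grows, $Z(\alpha+k\delta)$ turns counterclockwise, turns clockwise, or stays on
the line $\BR Z(\delta)$, according as $-\mathrm{Im}(Z(\alpha)/Z(\delta))$ is positive, negative, or zero.

\noindent
(b) The set $Z(\Delta)$ is closed and discrete. The real lines spanned by its nonzero elements have at most one
accumulation point.
\end{lemma}

\begin{proof}
The image of a chain is an arithmetic progression with difference $Z(\delta)$, which gives (a). The set $Z(\Delta)$ lies
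in finitely many such progressions. If $Z(\delta)=0$, it is finite. Otherwise, along each progression the lines converge
to $\BR Z(\delta)$.
\end{proof}

In the three cases of (a), we call the chain \textbf{increasing}, \textbf{decreasing}, or \textbf{flat}. Since these
cases are the signs of a linear function, they polarize the finite root system, with the flat chains forming a Levi
subsystem.

Until the proof of Theorem~\ref{thm:stab}, we take $Z=-\deg+\sqrt{-1}\,\rk$, where the rank and the degree are computed
on $\BP^1$. The type of a chain is then the sign of
\begin{equation}\label{eq:rank}
  \rk(\alpha)=\chi(\alpha,\delta).
\end{equation}
Thus the even and the odd shifts of the bundles $F_{i,k}$ lie in increasing and decreasing chains, respectively. We call
these objects \textbf{monotone}. Exceptional torsion sheaves lie in flat chains, which form one component of type
$A_{n_x-1}$ for each of the three orbifold points $x$. Every $A\in\cE$ splits as
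\begin{equation*}
  A=A^{\mathrm{mon}}\oplus\bigoplus_{x}A^x,
\end{equation*}
where $A^{\mathrm{mon}}$ is a sum of monotone objects and $A^x$ lies over the closed point $x\in\Sigma$. We call $A$
\textbf{flat} if $A^{\mathrm{mon}}=0$.

\subsection{Thick subcategories}
\

We first note that long sheaves are orthogonal to very few objects.

\begin{lemma}\label{lem:long}
Let $L$ be a long sheaf over $x$. If $A$ is monotone or is a long sheaf over $x$, then $\Hom^*(A,L)\neq0$ and
$\Hom^*(L,A)\neq0$.
\end{lemma}

\begin{proof}
Let $A$ be a bundle. It maps onto some simple sheaf over $x$, and $\Hom(A,-)$ is exact on torsion sheaves. All simple
sheaves over $x$ occur in $L$ and in $\tau L$. Hence $\Hom(A,L)\neq0$ and $\Hom^1(L,A)\cong\Hom(A,\tau L)^\vee\neq0$.

If $A$ is long, then it has a quotient of length at most $n_x$ with the same socle as $L$. This quotient embeds into $L$.
The roles of $A$ and $L$ are symmetric here.
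\end{proof}

We call a thick subcategory of $\cE$ \textbf{short} if it contains no long sheaf.

\begin{lemma}\label{lem:admissible}
A thick subcategory $\cW\subset\cE$ is admissible if it is short or if it contains a monotone object.
\end{lemma}

\begin{proof}
If $E\in\cW$ is exceptional, then $\cW$ is generated by $\cW\cap E^\perp$ and $E$. A nonzero short subcategory contains
an exceptional object, so we may iterate this step. The process stops, because the classes of an exceptional sequence are
linearly independent. If $\cW$ contains a monotone object $E$, then $E$ is exceptional and $\cW\cap E^\perp$ is short by
Lemma~\ref{lem:long}.
\end{proof}

\subsection{Local orthogonality}
\

Let $\eta$ be the generic point of $\Sigma$. For $M\in\cC$ and any point $y\in\Sigma$, let $J_y(M)$ be the set of all $k$
such that $y$ lies in the support of $M_k$. Explicitly, for a closed point~$x$,
\begin{equation*}
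  J_\eta(M)=\{k\mid M_k^{\mathrm{mon}}\neq0\},\qquad J_x(M)=J_\eta(M)\cup\{k\mid M_k^x\neq0\}.
\end{equation*}
Define the \textbf{width} at $y$ by $w_y(M)=\max J_y(M)-\min J_y(M)$, with $w_y(M)=0$ if $J_y(M)$ is empty. Then
$w_x(M)\geq w_\eta(M)$, with equality for all but finitely many~$x$.

The following result is the key step in the proofs of both transitivity and faithfulness.

\begin{proposition}\label{prop:local}
Let $M\in\cC$ be nonnegative.

\noindent
(a) If $M\in\cC_{[a,b]}$ with $a<b$, then $\Hom^*(M_a,M_b)=0$.

\noindent
(b) Suppose that $w_x(M)>w_\eta(M)$, and put $a=\min J_x(M)$, $b=\max J_x(M)$. Then
\begin{equation*}
  \Hom^*(M_a^x,M_b)=0=\Hom^*(M_a,M_b^x).
\end{equation*}
\end{proposition}

\begin{proof}
In both parts, $j=b-a$ is positive. Hence the complex $\sH=\sH(M,M\sh{-j})$ on $\Sigma$ has zero hypercohomology. It is an
iterated extension of the complexes
\begin{equation*}
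  \sH_{k,l}=\sH(M_k,M_l\sh{l-k-j}).
\end{equation*}
By~\eqref{eq:koszul}, the stalk of $\sH_{k,l}$ at $y$ vanishes unless $k,l\in J_y(M)$ and $l-k\geq j$. In part (a), only
$\sH_{a,b}=\sH(M_a,M_b)$ can be nonzero, and the claim follows.

In part (b), all $\sH_{k,l}$ vanish at $\eta$, since $j>w_\eta(M)$. Thus $\sH$ has finite support. Having no
hypercohomology, it is zero. Only $\sH_{a,b}$ contributes to its stalk at $x$, so $\sH(M_a,M_b)$ vanishes at $x$. The
direct summands $\sH(M_a^x,M_b)$ and $\sH(M_a,M_b^x)$ are supported at $x$, and therefore they are zero.
\end{proof}


\section{Transitivity}\label{sec:transitivity}

\subsection{Reduction of width}
\

We shrink the flat parts until their widths match that of the monotone part, and then we shrink the monotone part.

\begin{proposition}\label{prop:reduction}
For every nonnegative $M\in\cC$, there is $g\in\Br$ such that either $gM\in\cE\sh{k}$ for some $k$, or
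$gM=\bigoplus_xA_x\sh{k_x}$ with $A_x\in\cE$ lying over distinct closed points $x$.
\end{proposition}

\begin{proof}
All objects in the $\Br$-orbit of $M$ are nonnegative. Replace $M$ by one of them for which the pair
\begin{equation*}
  \Big(w_\eta(M),\ \sum_x\big(w_x(M)-w_\eta(M)\big)\Big)
\end{equation*}
is lexicographically smallest.

\smallskip
\noindent
\emph{Step 1: flat chains.} We claim that $w_x(M)=w_\eta(M)$ for all $x$. Suppose that $w_x(M)>w_\eta(M)$, and let $a<b$
be as in Proposition~\ref{prop:local}(b). Then at least one of $M_a,M_b$ is flat. Moreover, one of the following holds:
\begin{enumerate}[leftmargin=1cm]
\item[(i)] $M_b$ is flat and $\thick(M_b^x)$ is short;
\item[(ii)] $M_a$ is flat and $\thick(M_a^x)$ is short.
\end{enumerate}
Indeed, by Proposition~\ref{prop:local}(b) and Lemma~\ref{lem:long}, a monotone summand of $M_a$ forces (i), and a
monotone summand of $M_b$ forces (ii). If both objects are flat, the same two results show that $\thick(M_a^x)$ and
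$\thick(M_b^x)$ cannot both contain long sheaves.

Let $\cW$ be the short subcategory so obtained. It is admissible by Lemma~\ref{lem:admissible}, and $\beta_\cW$ is a
product of twists in objects over $x$. These twists fix the objects supported away from $x$, and they do not change the
restriction of any object to $\Sigma\setminus\{x\}$. In particular, $\beta_\cW^{\pm1}$ preserves $J_y$ for all $y\neq x$,
including $y=\eta$.

In case (i), we apply $\beta_\cW$ to each factor $M_k\sh{k}$ of $M$ and use Lemma~\ref{lem:twist}:
\begin{itemize}[leftmargin=0.7cm]
\item for $k\notin[a,b]$, the factor is supported away from $x$ and is fixed;
\item for $k=a$, it stays in degree $a$, since $M_a\in{}^\perp\cW$;
\item for $a<k<b$, its image lies in $\cC_{[k-1,k]}$;
\item for $k=b$, the summand $M_b^x$ moves to degree $b-1$, while the rest is supported away from $x$ and is fixed.
\end{itemize}
Therefore $J_x(\beta_\cW M)\subset[a,b-1]$. In case (ii), we have $M_a^x\in\cW$ and $M_b\in\cW^\perp$, and the same
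reasoning gives $J_x(\beta_\cW^{-1}M)\subset[a+1,b]$. Either conclusion contradicts the minimality, which proves the
claim.

If $J_\eta(M)$ is empty, then $M$ is a direct sum of objects lying over distinct closed points. By the claim, each of
them sits in a single degree, and we are done.

\smallskip
\noindent
\emph{Step 2: monotone chains.} Otherwise, let $a$ and $b$ be the extreme elements of $J_\eta(M)$. Step 1 gives
$M\in\cC_{[a,b]}$. Suppose that $a<b$. Since $M_b$ has a monotone summand, $\cW=\thick(M_b)$ is admissible by
Lemma~\ref{lem:admissible}. Also $M_a\in{}^\perp\cW$ by Proposition~\ref{prop:local}(a). Lemma~\ref{lem:twist} now yields
$\beta_\cW M\in\cC_{[a,b-1]}$, so $w_\eta$ has dropped. This contradiction shows that $a=b$.
\end{proof}

\subsection{Spherical objects and collections}
\

Assertion (B) is now immediate.

\begin{theorem}\label{thm:spherical}
The group $\Br$ acts transitively on the isomorphism classes of spherical objects of $\cD$.
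\end{theorem}

\begin{proof}
By Lemma~\ref{lem:lift}, a spherical object has a nonnegative lift $M$, and $M$ is indecomposable.
Proposition~\ref{prop:reduction} gives $gM=E\sh{k}$ with $E\in\cE$. Here $\Hom^*(E,E)$ is the part of
$\Hom^*_\cD(M,M)$ with $j=0$, so $E$ is exceptional. By Corollary~\ref{cor:dual}(a), the orbit of $M$ in $\cD$ contains
a shift of some $S_i$. All these shifts lie in one orbit, because in $\cD$ we have $\sigma_iS_i\cong S_i[-1]$, and
$\sigma_i\sigma_jS_i$ is a shift of $S_j$ for $i\sim j$.
\end{proof}

\begin{definition}
A family $(M_i)_{i\in I}$ in $\cD$ is a \textbf{$\Gamma$-collection} if
$\Hom^*_\cD(M_i,M_j)\cong\Hom^*_\cD(S_i,S_j)$ as graded vector spaces for all $i,j$.
\end{definition}

Such collections can be straightened all at once.

\begin{theorem}\label{thm:collections}
For every $\Gamma$-collection $(M_i)_{i\in I}$, there are $g\in\Br$, $m\in\BZ$, and $\nu\in\Aut(\Gamma)$ such that
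$M_i\cong gS_{\nu(i)}[m]$ for all $i$.
\end{theorem}

\begin{proof}
Lift each $M_i$ to $\cC$. For an odd vertex $j$ adjacent to $i$, the line $\Hom^1_\cD(M_j,M_i)$ is homogeneous. As
$\Gamma$ is a tree, the lifts can be chosen so that all these lines have degree $0$. By~\eqref{eq:serre}, the lines
$\Hom^1_\cD(M_i,M_j)$ then have degree $1$. Hence $\bigoplus_iM_i$ is nonnegative, and
Proposition~\ref{prop:reduction} applies. In its second alternative, the objects $gM_i$ would all lie over one point,
since they are indecomposable and $\Gamma$ is connected. So in either case we may assume that
\begin{equation*}
  M_i\in\cE,\qquad \Hom^*(M_i,M_j)\cong\Hom^*(S_i,S_j)\qquad\forall\, i,j\in I.
\end{equation*}

The $M_i$ form an exceptional sequence of length $n$. Thus $\psi\colon[S_i]\mapsto[M_i]$ is an automorphism of $K$
preserving $\chi$. It commutes with $\tau$, which is determined by $\chi(\alpha,\alpha')=-\chi(\alpha',\tau\alpha)$, and
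it sends $\delta$ to $\pm\delta$. After shifting all $M_i$ by $[1]$ if needed, we have $\psi(\delta)=\delta$.
By~\eqref{eq:rank}, $\psi$ preserves the rank, and with it the polarization. Therefore each $M_i$ is monotone:
\begin{equation*}
  M_i=F_{\nu(i),k_i}[m_i],\qquad d_{\nu(i)}=d_i,\qquad m_i \text{ has the parity of } i.
\end{equation*}

By~\eqref{eq:euler}, the class $-\sum_{j\sim i}[S_j]$ equals $(1+\tau)[S_i]$ for even $i$, and $(1+\tau^{-1})[S_i]$ for
odd $i$. We apply $\psi$ to these identities and take degrees. Put $u_i=k_i$ for even $i$ and $u_i=k_i+1$ for odd $i$.
Using $\deg F_{i,k}=d_ik$ and $2d_i=\sum_{j\sim i}d_j$, we obtain
\begin{equation*}
  2d_iu_i=\sum_{j\sim i}d_ju_j\qquad\forall\, i\in I.
\end{equation*}
So each $u_i$ is a weighted average of its neighbors, and all $u_i$ are equal to one integer $k$. For an odd vertex $j$
adjacent to $i$, the condition $\Hom^1(M_j,M_i)\neq0$ and~\eqref{eq:bundles} give $m_j=m_i+1$ and $\nu(j)\sim\nu(i)$.
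Hence $M_i=S^{(k)}_{\nu(i)}[m]$ with $m$ independent of $i$. The $M_i$ are distinct, so $\nu\in\Aut(\Gamma)$.

It remains to change $k$. Let $\cW$ be generated by the mutually orthogonal bundles $F_{j,k-1}$. By~\eqref{eq:euler}
and~\eqref{eq:twist}, the element $\beta_\cW$ sends $F_{j,k-1}[1]$ to $F_{j,k-1}\sh{-1}$, and $F_{i,k}$ to
$F_{i,k-2}[1]$. Thus $\beta_\cW S_i^{(k)}\cong S_i^{(k-1)}$ in $\cD$ for all $i$, which completes the proof.
\end{proof}


\section{Faithfulness and its Corollaries}\label{sec:faithful}

\subsection{Comparing first steps}
\

We shall prove that all ways of simplifying a braid give the same element of $\Br$. The next lemma lets us compare any two
first steps.

\begin{lemma}\label{lem:apex}
Let $M\in\cC_{\geq0}$ be nonnegative, with $M\notin\cE$ and $J_\eta(M)\neq\emptyset$. Then there is a nonzero admissible
subcategory $\cW_*\subset M_0^\perp$ such that $\thick(\cW_*,E)$ is admissible for every exceptional $E\in M_0^\perp$.
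\end{lemma}

\begin{proof}
By Proposition~\ref{prop:local}(a), $M_0^\perp$ contains the top component of $M$, so it is nonzero. If $\thick(M_0)$ is
admissible, then so is $M_0^\perp$ by Theorem~\ref{thm:CB}, and we take $\cW_*=M_0^\perp$.

Otherwise, Lemma~\ref{lem:admissible} shows that $M_0$ is flat and that $\thick(M_0^x)$ contains a long sheaf for some
$x$. Let $\cW_*$ consist of the objects of $M_0^\perp$ lying over $x$. By Lemma~\ref{lem:long}, all objects of
$M_0^\perp$ are flat, and $\cW_*$ is short, hence admissible. An exceptional $E\in M_0^\perp$ either belongs to $\cW_*$,
or lies over another point and is orthogonal to $\cW_*$. In both cases, $\thick(\cW_*,E)$ is admissible.

It remains to show that $\cW_*\neq0$. We have $\min J_x(M)=0<\min J_\eta(M)$, so $w_x(M)>w_\eta(M)$. For
$b=\max J_x(M)$, Proposition~\ref{prop:local}(b) gives $\Hom^*(M_0^x,M_b)=0$ and $M_b^x\in\cW_*$. By
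Lemma~\ref{lem:long}, the first property forces $M_b$ to be flat. As $b\in J_x(M)$, we conclude that $M_b^x\neq0$.
\end{proof}

\subsection{Faithfulness}
\

Let $S=\bigoplus_iS_i\in\cE$. We begin with the graded statement.

\begin{proposition}\label{prop:graded.faithful}
If $g\in\Br$ satisfies $gS\in\cE$, then $g=1$.
\end{proposition}

\begin{proof}
Let $\cP=\{h\in\Br\mid hS\in\cC_{\geq0}\}$, and let $\ell\colon\Br\to\BZ$ be the homomorphism with $\ell(\sigma_i)=-1$.
An element $h$ acts on $K[t^{\pm1}]$ with determinant $(-t)^{\ell(h)}$. For $h\in\cP$, its matrix has entries in
$\BZ[t]$, so $\ell(h)\geq0$. If $hS\in\cE$, the entries are integers, so $\ell(h)=0$.

A \textbf{reduction} of $h\in\cP$ is a list $(E_1,\ldots,E_r)$ of exceptional objects such that
$\beta_{E_r}\cdots\beta_{E_1}hS\in\cE$. Its \textbf{value} is $\beta_{E_r}\cdots\beta_{E_1}\in\Br$. Necessarily
$r=\ell(h)$. We show by induction on $\ell(h)$ that $h$ has a reduction, and that all its reductions have the same value
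$\gamma(h)$.

Put $M=hS$. If $M\in\cE$, the empty list is the only reduction. Now let $M\notin\cE$. The object $M$ is nonnegative. It
generates $\cC$ together with its grading shifts, so $J_\eta(M)\neq\emptyset$. Let $\cW_*$ be as in
Lemma~\ref{lem:apex}, and fix an exceptional $E_*\in\cW_*$. By Lemma~\ref{lem:twist}(3), for any admissible $\cW$ we
have
\begin{equation}\label{eq:divisor}
  \beta_\cW h\in\cP\iff\cW\subset M_0^\perp.
\end{equation}
In particular, $\beta_{E_*}h\in\cP$. Hence $\ell(h)\geq1$, and by induction $h$ has a reduction starting with $E_*$.

Consider any reduction of $h$, and let $E$ be its first term. Inverse twists preserve $\cC_{\geq0}$ by
Lemma~\ref{lem:twist}(2). Therefore $\beta_Eh\in\cP$, and $E\in M_0^\perp$ by~\eqref{eq:divisor}. The remaining terms form
a reduction of $\beta_Eh$, so by induction the value depends only on $E$. To compute it, take the admissible subcategory
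$\cW=\thick(\cW_*,E)\subset M_0^\perp$ and an exceptional sequence $(E'_1,\ldots,E'_s)$ generating it, with $E'_s=E$.
By~\eqref{eq:divisor} and induction, $\beta_\cW h$ has a reduction. Placing $(E'_s,\ldots,E'_1)$ in front of it, we get
a reduction of $h$ that starts with $E$ and has the value
\begin{equation*}
  \gamma(\beta_\cW h)\,\beta_\cW.
\end{equation*}
Since $E_*\in\cW$ too, Corollary~\ref{cor:dual}(b) shows that a reduction starting with $E_*$ has this same value. This
completes the induction.

Finally, write $g=vc^{-N}$ as in Corollary~\ref{cor:dual}(c). We have $c^{-N}S\in\cE\sh{N}$, so $c^{-N}\in\cP$. Both $v$
and $c^N$ are values of reductions of $c^{-N}$. Thus $v=c^N$ and $g=1$.
\end{proof}

Forgetting the grading, we obtain a strong form of assertion (A).

\begin{theorem}\label{thm:faithful}
Let $g\in\Br$, $m\in\BZ$, and let $\nu$ be a permutation of $I$ such that $gS_i\cong S_{\nu(i)}[m]$ in $\cD$ for all $i$.
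Then $g=1$, $m=0$, and $\nu=\mathrm{id}$. In particular, $\Br$ acts faithfully on $\cD$, and the triple $(g,m,\nu)$ in
Theorem~\ref{thm:collections} is unique.
\end{theorem}

\begin{proof}
The image of $g$ in $W$ either preserves the set of positive roots or sends it to its negative. As $W$ is infinite, this
image is trivial. Hence $\nu=\mathrm{id}$. By Lemma~\ref{lem:lift}, we have $gS_i\cong S_i[m]\sh{k_i}$ in $\cC$. Since $g$
preserves the degrees of the lines $\Hom^1_\cD(S_j,S_i)$ for $i\sim j$, all $k_i$ are equal to one integer $k$. Then
$c^kgS\in\cE$, so $g=c^{-k}$ by Proposition~\ref{prop:graded.faithful}. As $\bar c$ has infinite order, $k=0$. Thus
$g=1$, and so $m=0$.
\end{proof}

\subsection{Autoequivalences and stability conditions}
\

We now deduce assertion (C).

\begin{corollary}\label{cor:auteq}
Let $\Phi$ be a $\BC$-linear exact autoequivalence of $\cD$.

\noindent
(a) There are unique $g\in\Br$ and $m\in\BZ$ such that $g^{-1}\Phi[-m]$ preserves $\cH$.

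\noindent
(b) For a suitable line bundle $\mathcal{L}$ on $X$ and suitable $g\in\Br$, $m\in\BZ$, the functor
$g^{-1}\Phi(-\otimes\mathcal{L})[-m]$ permutes the skyscraper sheaves of the points of the exceptional fibre.
\end{corollary}

\begin{proof}
Part (a) follows from Theorems~\ref{thm:collections} and~\ref{thm:faithful}, applied to $(\Phi S_i)_{i\in I}$.

In particular, $\Phi$ acts on $K$ as $\pm w\nu$ with $w\in W$ and $\nu\in\Aut(\Gamma)$, and the assignment
$\Phi\mapsto\nu$ is multiplicative. Line bundles on $X$ have arbitrary degrees on the exceptional curves, so they act on
$K$ as the translations by all coweights. The corresponding elements of $\Aut(\Gamma)$ permute the vertices with $d_i=1$
transitively. Hence we can choose $\mathcal{L}$ so that the automorphism $\nu$ attached to $\Phi(-\otimes\mathcal{L})$
fixes the vertex $0$. By (a), for suitable $g$ and $m$, the functor in (b) preserves $\cH$, $S_0$, and $\delta$. Under
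the McKay correspondence, the skyscraper sheaves are the $G$-clusters supported at the origin. These are exactly the
objects of $\cH$ of class $\delta$ that have no quotient $S_i$ with $i\neq0$, so they are permuted.
\end{proof}

For assertion (D), we return to chains, now with an arbitrary central charge.

\begin{theorem}\label{thm:stab}
The space $\Stab(\cD)$ is connected. It is the universal covering of $\mathfrak{h}^{\mathrm{reg}}/W$, and it is
contractible.
\end{theorem}

\begin{proof}
Take a stability condition with central charge $Z$. By local finiteness, every object is a finite iterated extension of
stable ones. A stable object $M$ satisfies $([M],[M])=2-\dim\Hom^1_\cD(M,M)$, so its class is a root. By
Lemma~\ref{lem:monotone}(b), the numbers $|Z(M)|$ for stable $M$ are bounded away from zero, and their phases miss an
interval modulo $\BZ$. Rotation does not change the connected component, so we may assume that these phases stay away
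from the integers. Then $\mathrm{Im}\,Z$ is bounded below by a positive constant on the nonzero objects of the heart.
Thus the heart has finite length, and the classes of its simple objects $M_1,\ldots,M_n$ form a basis of $K$.

For $a\neq b$, the space $\Hom^*_\cD(M_a,M_b)$ is concentrated in degree $1$, so $([M_a],[M_b])\leq0$. The Gram matrix of
this basis is indecomposable. Indeed, otherwise $\cD$ would be an orthogonal sum of two nonzero subcategories, which is
impossible because the $S_i$ generate $\cD$ and $\Gamma$ is connected. In particular, no $[M_a]$ lies in the radical, so
all diagonal entries are $2$. The matrix is positive semidefinite and degenerate, hence it is a symmetric affine Cartan
matrix. Its type is determined by the root lattice $K/\BZ\delta$, so its diagram is $\Gamma$.

After relabeling, the $M_a$ therefore form a $\Gamma$-collection. By Theorem~\ref{thm:collections}, an element of $\Br$
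and a shift move our stability condition to one for which all $S_i$ are stable with phases in $(0,1)$. Both operations
preserve $\Stab_0(\cD)$, so $\Stab(\cD)=\Stab_0(\cD)$.

If $(g,k)\in\Br\times\BZ$ acts trivially on this space, then $g[2k]$ preserves $\cH$ and permutes its simple objects.
Theorem~\ref{thm:faithful} gives $g=1$ and $k=0$. Hence the covering in Theorem~\ref{thm:bridgeland} is universal, and it
is contractible by Theorem~\ref{thm:PS}.
\end{proof}


\end{document}
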